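\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\MS}{\mathfrak S}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Stability of the Ma--Trudinger--Wang condition on closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the metrics on a closed manifold of dimension at least three for which the Ma--Trudinger--Wang condition survives all small perturbations. They are exactly the metrics that satisfy a uniform version of the condition, and this version is $C^4$-open in every dimension. No assumption is made on the cut locus. We also show that a Riemannian quotient of a compact Lie group with a bi-invariant metric satisfies the uniform condition if and only if it is positively curved. Hence the condition holds near all compact rank one symmetric spaces, and on open sets of metrics on infinitely many homotopy types of simply connected $7$-manifolds. Stability was previously known in the absence of conjugate cut points and near round spheres. The proof adapts the index form argument used by Itoh--Tanaka and Metsch for the Lipschitz continuity of the focalization time.
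\end{abstract}

\tableofcontents

\section{Introduction}

The Ma--Trudinger--Wang (MTW) condition governs the regularity of optimal transport for the squared distance on a closed Riemannian manifold. When it fails, some optimal maps between smooth positive densities are discontinuous \cite{Loeper1,FRV1}. When it holds, two recent preprints \cite{OA1,OA2} show that injectivity domains are convex and that optimal maps between densities bounded away from zero and infinity are H\"older continuous.

The condition goes back to \cite{MTW,TW}. It was verified by Loeper \cite{Loeper2} for round spheres, by Kim and McCann \cite{KM} for their products and Riemannian quotients, and by Delano\"e and Rouvi\`ere \cite{DR} for all compact rank one symmetric spaces. The search for examples without symmetry leads to the \emph{stability problem}: for which metrics does the condition persist under small perturbations? We refer to the surveys \cite{Figalli,Villani2} for background.

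The difficulty comes from cut points that are also conjugate points. The MTW tensor is unbounded near them, and they move with the metric. If there are no such points, the strict form of the condition is $C^4$-stable by the work of Loeper and Villani \cite{LV}. In their presence, stability was proved at the round sphere, by Figalli and Rifford \cite{FR} in dimension two and by Figalli, Rifford and Villani \cite{FRV2} in all dimensions; see also \cite{DG}. These proofs rest on explicit computations for the round metric. To our knowledge the problem has remained open beyond these cases, already for $\mathbb{CP}^2$, and spheres were the only simply connected manifolds known to carry an open set of MTW metrics.

We solve the problem in dimension at least three (Theorems \ref{thmA} and \ref{thmB}). We then show that the resulting criterion is met by every positively curved Riemannian quotient of a compact Lie group (Theorem \ref{thmC}).

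The method comes from the proof that the focalization time is Lipschitz, due to Itoh and Tanaka \cite{IT} and carried over to spacetimes by Metsch \cite[Lemma 3.1 and Theorem 3.3]{Metsch}. That proof plays two properties of the index form against each other. The form depends in a Lipschitz way on the geodesic, even at conjugate points, and it changes at a definite linear rate with the length of the segment. We write the MTW tensor as an extremal value of an expression in the index form, and we shorten the segment instead of prolonging it. The linear gain then absorbs the Lipschitz errors, whatever the type of the conjugate point.

Two questions are left open. For surfaces we prove that our criterion is sufficient, but not that it is necessary. We also do not decide whether it follows from the usual strict MTW condition when there are conjugate cut points.

Let us also mention \cite{Villani1}, which treats the complementary question of passing the MTW condition to limits.

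\subsection{Setting and results}

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, and all metrics are smooth. For a metric $g=\ip\cdot\cdot$ with distance $d$, we set
\begin{align*}
\K&:=\{(x,p)\in TM\mid d(x,\exp_xp)=|p|\},\\
I(x)&:=\{p\in T_xM\mid (x,tp)\in\K\text{ for some }t>1\}.
\end{align*}
The set $\K$ is compact, and the open set $I(x)$ is the \emph{injectivity domain} of $x$. For $p\in I(x)$, let $A(x,p)$ be the Hessian of $\frac12d^2(\cdot,\exp_xp)$ at $x$, viewed as a symmetric endomorphism of $T_xM$.

\begin{definition}[MTW conditions and stability]
For $p\in I(x)$ and $\xi,\eta\in T_xM$, the \emph{MTW tensor} is, up to a positive factor,
\[
\MS_{x,p}(\xi,\eta):=-\frac{d^2}{dr^2}\Big|_{r=0}\ip{A(x,p+r\eta)\xi}{\xi}.
\]
\begin{enumerate}[(i)]
\item The metric $g$ is \emph{MTW} if $\MS_{x,p}(\xi,\eta)\ge0$ whenever $\ip\xi\eta=0$.
\item It is \emph{stable} if all metrics in some $C^\infty$-neighbourhood of $g$ are MTW.
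\item It is \emph{uniformly MTW} if there are $K>0$ and $C\ge0$ such that
\begin{equation}\label{U}
\MS_{x,p}(\xi,\eta)\ge K\big(|\xi|^2+|A(x,p)\xi|^2\big)|\eta|^2-C\ip\xi\eta^2
\end{equation}
for all $x\in M$, $p\in I(x)$ and $\xi,\eta\in T_xM$.
\end{enumerate}
\end{definition}

Condition \eqref{U} is modelled on the estimate proved in \cite{FRV2} for nearly round spheres. If no cut point is conjugate, compactness shows that it is equivalent to the usual strict condition, namely $\MS\ge K|\xi|^2|\eta|^2$ for $\xi\perp\eta$ with some $K>0$. The first theorem therefore contains the stability result of \cite{LV}.

\begin{theorem}[Openness of the uniform condition]\label{thmA}
Let $g$ be uniformly MTW. Then there are $K>0$ and $C\ge0$ such that \eqref{U} holds for all metrics in a $C^4$-neighbourhood of $g$.
\end{theorem}

\begin{theorem}[Characterization of stable metrics]\label{thmB}
Let $n\ge3$. A metric is stable if and only if it is uniformly MTW.
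\end{theorem}

For the following class of manifolds, stability can be read off from the sectional curvature.

\begin{theorem}[Quotients of Lie groups]\label{thmC}
Let $\pi:G\to(M,g)$ be a Riemannian submersion from a compact connected Lie group with a bi-invariant metric. The following are equivalent:
\begin{enumerate}[(i)]
\item $g$ has positive sectional curvature;
\item $g$ is uniformly MTW;
\item $g$ is stable.
\end{enumerate}
\end{theorem}

\begin{corollary}[Open sets of MTW metrics]\label{corD}
All metrics $C^4$-close to the standard metric of $S^n$, $\mathbb{CP}^m$, $\mathbb{HP}^m$ or $\mathbb{OP}^2$ are uniformly MTW. The same holds near the standard positively curved metrics on the Berger, Wallach, Aloff--Wallach, Eschenburg and Bazaikin spaces.
\end{corollary}
\begin{proof}
Each of these metrics is positively curved. It is a Riemannian quotient of a compact Lie group $G$, equipped either with a bi-invariant metric or with a Cheeger deformation of one along a closed subgroup $H$; see \cite{Ziller}. Such a deformation is itself a Riemannian quotient of a bi-invariant metric on $G\times H$. Thus Theorems \ref{thmC} and \ref{thmA} apply.
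\end{proof}

The Aloff--Wallach spaces alone realize infinitely many homotopy types of simply connected $7$-manifolds. The preprints \cite{OA1,OA2} now apply to every metric in Corollary \ref{corD}. They give convex injectivity domains, and bi-H\"older optimal maps between densities bounded away from zero and infinity. None of our proofs uses these preprints.

The paper is organized as follows. Section \ref{sec:prelim} expresses the MTW tensor through the index form. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{sec:open}, \ref{sec:nec} and \ref{sec:lie}, respectively. Computations with radial directions and with conformal changes are deferred to Appendices \ref{app:rad} and \ref{app:conf}.

\section{Preliminaries}\label{sec:prelim}

Given $(x,p)\in TM$, put $\gamma(\tau):=\exp_x(\tau p)$. Until Section \ref{sec:lie}, we identify vector fields along $\gamma$ with curves in $T_xM$ by parallel transport. With $R(\tau)w:=R(w,\dot\gamma)\dot\gamma$, the Jacobi equation is $\ddot J+RJ=0$, and the \emph{index} of a field $X$ on $[0,t]$ is
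\[
\int_0^t|\dot X|^2-\ip{RX}{X}\,d\tau .
\]
For Jacobi fields $J$ and $W$, the Wronskian $\ip{\dot W}{J}-\ip{W}{\dot J}$ is constant. On a segment without conjugate points, Jacobi fields minimize the index among fields with the same end values.

For $p\in I(x)$, let $J$ be the Jacobi field with $J(0)=\xi$ and $J(1)=0$. Then $A(x,p)\xi=-\dot J(0)$, and $\ip{A(x,p)\xi}\xi$ is the index of $J$ on $[0,1]$. We also recall Loeper's formula \cite{Loeper1}, which in our normalization reads
\begin{equation}\label{diag}
\MS_{x,0}(\xi,\eta)=\tfrac23\ip{R(\xi,\eta)\eta}{\xi}.
\end{equation}

Let $(x,p)\in\K$ and $t\in[\frac34,1]$. The endpoints of a proper subsegment of a minimizing geodesic are not conjugate. Hence each pair $X=(\xi,z)\in T_xM\oplus T_xM$ determines a unique field on $[0,t]$ which is Jacobi on $[0,\frac12]$ and on $[\frac12,t]$ and satisfies
\[
X(0)=\xi,\qquad X(\tfrac12)=z,\qquad X(t)=0.
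\]
Its index defines a quadratic form $Q_t=Q_t(x,p)$ on $T_xM\oplus T_xM$. Integration by parts gives
\[
Q_tX=\big(-\dot X(0),\ \dot X(\tfrac12^-)-\dot X(\tfrac12^+)\big),
\qquad
Q_t=\begin{pmatrix}a&b^{T}\\ b&D_t\end{pmatrix},
\]
where the blocks $a$ and $b$ do not depend on $t$. The block $b$ is invertible, since $b\xi=0$ means that a Jacobi field vanishes at $\frac12$ together with its derivative. Since $\gamma$ is minimizing, $D_1\ge0$.

We call $X$ \emph{$t$-unbroken} if $b\xi+D_tz=0$, that is, if it is a Jacobi field on all of $[0,t]$. Every $z$ is the second component of exactly one $t$-unbroken pair.

The form $Q_t(x,p)$ is smooth in $(x,p,t)$ on a neighbourhood of $\K\times[\frac34,1]$, conjugate cut points included. If $g_j\to g$ in $C^4$, then the geodesics, the parallel transports and the operators $R(\tau)$ converge in $C^2$ as functions of $(x,p)$. Hence so do the forms $Q_t$.

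We write $\partial_\eta$ for the derivative with respect to $p$ in the direction $\eta$. For $w\in T_xM$, set
\begin{align*}
m_t(X,\eta)&:=(\partial_\eta b)\xi+(\partial_\eta D_t)z,\\
F_t(X,\eta,w)&:=\partial_\eta^2Q_t(X,X)+4\ip{m_t(X,\eta)}{w}+2\ip{D_tw}{w}.
\end{align*}

\begin{lemma}[MTW tensor and index form]\label{lem:formula}
Let $(x,p)\in\K$ and $t\in[\frac34,1]$ with $tp\in I(x)$. Every $\xi$ is the first component of exactly one $t$-unbroken pair $X$, and
\begin{equation}\label{formula}
t\,\MS_{x,tp}(\xi,\eta)=-\min_{w}F_t(X,\eta,w).
\end{equation}
Moreover, $C^{-1}|X|^2\le|\xi|^2+|A(x,tp)\xi|^2\le C|X|^2$, where $C$ depends only on $g$.
\end{lemma}
\begin{proof}
There is no conjugate point on $(0,t]$, so $D_t>0$ and $z=-D_t^{-1}b\xi$. Rescaling the parameter gives
\[
t^{-1}A(x,tp)=a-b^TD_t^{-1}b,
\]
and this identity persists for nearby $p$. Apply both sides to $(\xi,\xi)$ and differentiate twice in the direction $\eta$. With $m=m_t(X,\eta)$, the result is
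\[
-t\,\MS_{x,tp}(\xi,\eta)=\partial_\eta^2Q_t(X,X)-2\ip{D_t^{-1}m}{m},
\]
which is \eqref{formula}. The last claim follows from $t^{-1}A(x,tp)\xi=a\xi+b^Tz$, since $a$, $b$ and $b^{-1}$ are bounded on $\K$.
\end{proof}

\section{Openness of the uniform condition}\label{sec:open}

In this section we prove Theorem \ref{thmA}. The function $F_1$ makes sense on the whole compact set $\K$, and we use it to restate \eqref{U}.

\begin{definition}[Configurations]
A \emph{configuration} is a tuple $(x,p,X,\eta)$ such that $(x,p)\in\K$, the pair $X=(\xi,z)\ne0$ is $1$-unbroken, $\eta\neq0$ and $\ip\xi\eta=0$. Its \emph{defect} is
\[
\mu:=\inf_wF_1(X,\eta,w)\in[-\infty,\infty).
\]
The configuration is \emph{degenerate} if $\mu\ge0$.
\end{definition}

Theorem \ref{thmA} follows at once from the next proposition, whose proof takes up the rest of the section.

\begin{proposition}[Criterion for uniformity]\label{prop:crit}
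\leavevmode
\begin{enumerate}[(i)]
\item If $g$ has no degenerate configuration, then \eqref{U} holds with common constants on a $C^4$-neighbourhood of $g$.
\item If $g$ is uniformly MTW, then it has no degenerate configuration.
\end{enumerate}
\end{proposition}

\subsection{Shortening a geodesic}

The first lemma is the counterpart of \cite[Lemma 1.3]{IT} and \cite[Theorem 3.3]{Metsch}.

\begin{lemma}[Linear growth of the index form]\label{lem:growth}
There is $c_0>0$ such that $D_{1-s}\ge D_1+c_0s\operatorname{Id}$ on $\K$ for all $s\in[0,\frac14]$.
\end{lemma}
\begin{proof}
Let $J_t$ be the Jacobi field with $J_t(\frac12)=z$ and $J_t(t)=0$. The only part of $\ip{D_tz}z$ that depends on $t$ is $-\ip{\dot J_t(\frac12)}z$. The Jacobi field $W:=\partial_tJ_t$ satisfies $W(\frac12)=0$ and $W(t)=-\dot J_t(t)$. Evaluating the Wronskian of $W$ and $J_t$ at $\frac12$ and at $t$, we find
\begin{equation}\label{HJ}
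\frac d{dt}\ip{D_tz}z=-\ip{\dot W(\tfrac12)}z=-|\dot J_t(t)|^2 .
\end{equation}
The map $z\mapsto\dot J_t(t)$ is injective. By compactness, $|\dot J_t(t)|^2\ge c_0|z|^2$ on $\K\times[\frac34,1]$.
\end{proof}

The next lemma carries information from a cut point back into the injectivity domain. The vectors $\hat X$ and $\hat\eta$ will be zero until Section \ref{sec:nec}.

\begin{lemma}[Shortening]\label{lem:short}
Let $(x,p,X,\eta)$ be a configuration with defect $\mu>-\infty$. Let $\hat X$ and $\hat\eta$ be such that
\begin{equation}\label{range}
m_1(\hat X,\eta)+m_1(X,\hat\eta)\in\operatorname{range}D_1 .
\end{equation}
Along a sequence $s\downarrow0$, suppose that $X_s=(\xi_s,z_s)$ is $(1-s)$-unbroken and that
\[
X_s=X+\sigma_s\hat X+O(s),\qquad \eta_s=\eta+\sigma_s\hat\eta+O(s),\qquad \sigma_s=O(\sqrt s).
\]
Then $\limsup_{s\downarrow 0}\MS_{x,(1-s)p}(\xi_s,\eta_s)\le-\mu$.
\end{lemma}
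\begin{proof}
Write the vector in \eqref{range} as $D_1w_1$. The form $Q_t$ and its $p$-derivatives are Lipschitz in $t$, and $\sigma_s^2=O(s)$. Therefore
\begin{align*}
\partial^2_{\eta_s}Q_{1-s}(X_s,X_s)&=\partial_\eta^2Q_1(X,X)+O(\sqrt s),\\
m_{1-s}(X_s,\eta_s)&=m_1(X,\eta)+\sigma_sD_1w_1+O(s).
\end{align*}
Together with Lemma \ref{lem:growth}, this gives for every $w$
\begin{align*}
F_{1-s}(X_s,\eta_s,w)\ge{}& F_1(X,\eta,w)+4\sigma_s\ip{D_1w_1}{w}\\
&-C\sqrt s-Cs|w|+2c_0s|w|^2 .
\end{align*}
The first two terms on the right add up to $F_1(X,\eta,w+\sigma_sw_1)+O(\sqrt s)$, with an error independent of $w$. The last two add up to at least $-C^2s/(8c_0)$. Hence $\min_wF_{1-s}(X_s,\eta_s,w)\ge\mu-O(\sqrt s)$. Since $(1-s)p\in I(x)$, the claim follows from \eqref{formula}.
\end{proof}

Given a configuration, the \emph{shortened pair} is
\begin{equation}\label{Xs}
X_s=(\xi_s,z):=(-b^{-1}D_{1-s}z,\ z).
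\end{equation}
It is $(1-s)$-unbroken and satisfies $X_s=X+O(s)$.

\subsection{Proof of Proposition \ref{prop:crit}}

\begin{proof}
(i) Suppose the conclusion fails. Then there are metrics $g_j\to g$ in $C^4$ and data $(x_j,p_j,\xi_j,\eta_j)$ violating \eqref{U} for $g_j$ with $K=1/j$ and $C=j$. In particular $\xi_j,\eta_j\ne0$. Let $X_j$ be the $1$-unbroken pair with first component $\xi_j$, and normalize $|X_j|=|\eta_j|=1$. Along a subsequence, $(x_j,p_j,X_j,\eta_j)\to(x,p,X,\eta)$. The distance functions and exponential maps converge, so $(x,p)\in\K$. The forms $Q_1$ converge in $C^2$ near $(x,p)$. Hence $X$ is $1$-unbroken, and $|A(x_j,p_j)\xi_j|$ is bounded.

By \eqref{formula} for $g_j$, we have for every $w$
\[
F_1^{g_j}(X_j,\eta_j,w)\ge j\ip{\xi_j}{\eta_j}_{g_j}^2-O(1/j).
\]
For $w=0$ the left-hand side is bounded, so $\ip\xi\eta=0$. Passing to the limit for arbitrary $w$ gives $F_1(X,\eta,w)\ge0$. The limit is thus a degenerate configuration of $g$, a contradiction.

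(ii) Suppose that $(x,p,X,\eta)$ is degenerate, and let $X_s$ be given by \eqref{Xs}. Lemma \ref{lem:short} yields $\limsup\MS_{x,(1-s)p}(\xi_s,\eta)\le0$. On the other hand, $\ip{\xi_s}\eta\to0$ and $X_s\to X\ne0$. By \eqref{U} and the last claim of Lemma \ref{lem:formula}, the lower limit is positive. This is a contradiction.
\end{proof}

\section{Necessity of the uniform condition}\label{sec:nec}

In this section we prove Theorem \ref{thmB}. We start with an observation that holds in every dimension.

\begin{lemma}[Stable metrics are positively curved]\label{lem:pos}
A stable metric has positive sectional curvature.
\end{lemma}
\begin{proof}
Given $x$, choose a function $\varphi$ with $\varphi(x)=0$, $d\varphi(x)=0$ and $\nabla^2\varphi(x)=g$. The metric $e^{\ep\varphi}g$ has all sectional curvatures at $x$ lowered by $\ep$. For small $\ep>0$ it is MTW, so these curvatures are nonnegative by \eqref{diag}.
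\end{proof}

We first deduce the theorem from the following lemma, and prove the lemma afterwards.

\begin{lemma}[Making the defect positive]\label{lem:pert}
Let $n\ge3$. Suppose that $g$ has positive sectional curvature and a degenerate configuration. Then every $C^\infty$-neighbourhood of $g$ contains a metric having a configuration $(x,p,(\xi,z),\eta)$ with positive defect, for which either
\begin{enumerate}[(a)]
\item $\xi\ne0$, or
\item $\xi=0$ and $\ker D_1=\R z$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmB}]
Uniformly MTW metrics are stable by Theorem \ref{thmA}. Suppose that $g$ is stable but not uniformly MTW. By Proposition \ref{prop:crit}(i) it has a degenerate configuration. Lemmas \ref{lem:pos} and \ref{lem:pert} then give an MTW metric with a configuration of defect $\mu>0$ satisfying (a) or (b). We work with this metric. It suffices to find data as in Lemma \ref{lem:short} with $\ip{\xi_s}{\eta_s}=0$, because that lemma then contradicts the MTW condition.

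In case (a), take $X_s$ from \eqref{Xs} and
\[
\eta_s:=\eta-\frac{\ip{\xi_s}\eta}{|\xi_s|^2}\,\xi_s=\eta+O(s).
\]

In case (b), the range of $D_1$ is $z^\perp$. The number $\ip{-b^{-1}D_{1-s}z}{\eta}$ has a fixed weak sign along some sequence $s\downarrow0$. Choose $e\in\{\pm1\}$ such that its product with $e$ is nonpositive along this sequence. For $\hat z\in z^\perp$, put
\[
\hat\xi:=-b^{-1}D_1\hat z,\qquad \hat X:=(\hat\xi,\hat z),\qquad\hat\eta:=e\hat\xi .
\]
Condition \eqref{range} is a single linear equation for $\hat z$. As $\dim z^\perp\ge2$, it has a solution $\hat z\ne0$, and then $\hat\xi\ne0$.

For $|\sigma|\le1$, let $X_{s,\sigma}$ be the $(1-s)$-unbroken pair with second component $z+\sigma\hat z$. Then $X_{s,\sigma}=X+\sigma\hat X+O(s)$, and its first component $\xi_{s,\sigma}$ satisfies
\[
\psi_s(\sigma):=e\ip{\xi_{s,\sigma}}{\eta+\sigma\hat\eta}
=e\sigma\ip{\hat\xi}{\eta}+\sigma^2|\hat\xi|^2+O(s).
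\]
By the choice of $e$, we have $\psi_s(0)\le0$. Take $\sigma=\pm L\sqrt s$, with the sign that makes the linear term nonnegative. If the constant $L$ is large and $s$ is small, then $\psi_s(\sigma)>0$. Hence $\psi_s$ has a zero $\sigma_s=O(\sqrt s)$. The choices $X_s:=X_{s,\sigma_s}$ and $\eta_s:=\eta+\sigma_s\hat\eta$ have the required properties.
\end{proof}

\subsection{Conformal perturbations}

For a configuration $(x,p,X,\eta)$, let $Y$ be the Jacobi field along $\gamma$ with $Y(0)=0$ and $\dot Y(0)=\eta$. We change the metric in a way that keeps $\gamma$ minimizing.

\begin{lemma}[Conformal changes along a geodesic]\label{lem:conf}
Let $(x,p,X,\eta)$ be a configuration of $g$. Let $\varphi\ge0$ be smooth and vanish on $\gamma([0,1])$ and near $x$. Put $\tilde g:=e^\varphi g$.
\begin{enumerate}[(i)]
\item The curve $\gamma$ is a minimizing geodesic of $\tilde g$ with the same parallel transport, and $\tilde R(\tau)=R(\tau)-\frac12|p|^2\nabla^2\varphi$.
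\item Suppose that the $3$-jet of $\varphi$ vanishes along $\gamma$. Then $Q_1$ and $\partial_\eta Q_1$ are unchanged at $(x,p)$, and the defect increases by
\[
\frac{|p|^2}2\int_0^1\nabla^4\varphi(Y,Y,X,X)\,d\tau .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:conf}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:pert}}

Let $(x,p,X,\eta)$ be a degenerate configuration of $g$, with defect $\mu\ge0$. We write $X^\perp$ and $Y^\perp$ for the components normal to $\gamma$.

\begin{proof}
\emph{Step 1. We have $p\ne0$, and neither $X^\perp$ nor $Y^\perp$ vanishes identically.}
If $p=0$, then $\xi\neq0$ and $\MS_{x,0}(\xi,\eta)=-\mu\le0$ by Lemma \ref{lem:formula}. This contradicts \eqref{diag}. So $p\ne0$. For the shortened pair \eqref{Xs}, Lemma \ref{lem:short} gives
\begin{equation}\label{limsup}
\limsup_{s\downarrow0}\MS_{x,(1-s)p}(\xi_s,\eta)\le0 .
\end{equation}
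If $X^\perp\equiv0$, then $\xi$ and $\xi_s$ are multiples of $p$, with $\xi\ne0$, and so $\eta\perp p$. Lemma \ref{lem:rad}(i) then contradicts \eqref{limsup}. If $Y^\perp\equiv0$, then $\eta$ is a multiple of $p$ and $\xi\perp p$. Hence $X$ and $X_s$ are normal to $\gamma$. Since $\dot X_s(1-s)\to\dot X(1)\neq0$, Lemma \ref{lem:rad}(ii) contradicts \eqref{limsup}.

\medskip
\emph{Step 2. The case $\xi\ne0$.}
Nontrivial Jacobi fields have isolated zeros. Choose $\tau_0\in(0,\frac12)$ at which $X^\perp$ and $Y^\perp$ are both nonzero. Near $\gamma(\tau_0)$, use Fermi coordinates $(\tau,\nu)$ with $\nu\perp\dot\gamma(\tau)$. The arc $\gamma([0,1])$ is embedded. We may therefore shrink the chart so that it omits $x$, meets the arc only in $\{\nu=0\}$, and has $X^\perp(\tau)\ne0$ throughout. Let $\chi\ge0$ be compactly supported in the chart, with $\chi(\gamma(\tau_0))>0$.

The function $\varphi_4:=\chi|\nu|^4$ has vanishing $3$-jet along $\gamma$, and
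\begin{equation}\label{gain}
\begin{split}
&\int_0^1\nabla^4\varphi_4(Y,Y,X,X)\,d\tau\\
&\qquad=\int_0^1\chi\big(8|X^\perp|^2|Y^\perp|^2+16\ip{X^\perp}{Y^\perp}^2\big)\,d\tau>0 .
\end{split}
\end{equation}
By Lemma \ref{lem:conf}(ii), the configuration has positive defect for $e^{\delta\varphi_4}g$, for every $\delta>0$. If $\xi\neq0$, this proves the lemma.

\medskip
\emph{Step 3. Reducing the kernel when $\xi=0$.}
Now $X$ vanishes at $0$ and $1$, so it is normal to $\gamma$, and $D_1z=0$. Let $\Pi(\tau)$ be the orthogonal projection onto $\{\dot\gamma(\tau),X(\tau)\}^\perp$, and put
\[
\varphi_2:=\chi|\Pi(\tau)\nu|^2,\qquad g_\ep:=e^{\ep\varphi_2}g .
\]
A superscript $\ep$ marks objects defined by $g_\ep$. Near $(x,p)$ we have $Q_1^\ep=Q_1+O(\ep)$ in $C^2$. By Lemma \ref{lem:conf}(i), $R^\ep=R-\ep|p|^2\chi\Pi$. Thus $X$ remains a Jacobi field, and $D_1^\ep z=0$. We claim that, for some $c>0$ and all small $\ep>0$,
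\begin{equation}\label{gap}
\ip{D_1^\ep w}w\ge c\,\ep|w|^2\qquad\text{for all }w\perp z .
\end{equation}

Let $W$ and $W^\ep$ be the broken Jacobi fields of $g$ and $g_\ep$ determined by $(0,w)$. Then $W^\ep=W+O(\ep|w|)$, and the $g$-index of $W^\ep$ is at least $\ip{D_1w}w$. For $\ep\le1$ it follows that
\[
\ip{D_1^\ep w}w\ge\ep\Big(\ip{D_1w}w+|p|^2\int_0^1\chi|\Pi W|^2\,d\tau\Big)-C\ep^2|w|^2 .
\]
If the bracket vanishes, then $W$ is unbroken, hence normal, and $W(\tau_0)=\lambda X(\tau_0)$ for some $\lambda\in\R$. The Jacobi field $W-\lambda X$ vanishes at $0$ and $\tau_0$, so it is zero, and $w=\lambda z$. The bracket is therefore positive definite on $z^\perp$, which proves \eqref{gap}. In particular, $\ker D_1^\ep=\R z$.

\medskip
\emph{Step 4. The defect after Step 3.}
Since $\mu>-\infty$, we can write $m_1(X,\eta)=-D_1w_*$, and then
\[
\mu=\partial_\eta^2Q_1(X,X)-2\ip{D_1w_*}{w_*}.
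\]
In particular $\ip{m_1(X,\eta)}z=0$, so $\ip{m_1^\ep(X,\eta)}z=O(\ep)$. Lemma \ref{lem:scale}, applied to $g_\ep$, gives $\ip{m_1^\ep(X,p)}z=-|\dot X(1)|^2\ne0$. Hence there is $\eta_\ep=\eta+O(\ep)\,p$ with $m_1^\ep(X,\eta_\ep)\perp z$. As $\xi=0$, the tuple $(x,p,X,\eta_\ep)$ is a configuration of $g_\ep$.

The vector $\rho:=m_1^\ep(X,\eta_\ep)+D_1^\ep w_*$ is $O(\ep)$ and orthogonal to $z$. Expanding at $w_*$, we obtain
\[
F_1^\ep(X,\eta_\ep,w_*+w)=\mu+O(\ep)+4\ip\rho w+2\ip{D_1^\ep w}w,
\]
where the error is independent of $w$. The last two terms depend only on the component of $w$ in $z^\perp$. By \eqref{gap}, their sum is at least $-C\ep$. The new defect is therefore at least $-C\ep$.

Finally, apply Lemma \ref{lem:conf}(ii) to $g_\ep$ and $\delta\varphi_4$. This does not change $D_1^\ep$. The field $Y^\ep$ associated with $\eta_\ep$ converges to $Y$. So, by \eqref{gain}, the defect increases by at least $c'\delta$, with $c'>0$ independent of small $\ep$. Choosing first $\delta$ and then $\ep$ small, we obtain a metric as close to $g$ as we wish, with a configuration of positive defect satisfying (b).
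\end{proof}

\section{Quotients of compact Lie groups}\label{sec:lie}

In this section we prove Theorem \ref{thmC}. Theorem \ref{thmA} gives (ii)$\Rightarrow$(iii), and Lemma \ref{lem:pos} gives (iii)$\Rightarrow$(i). For the remaining implication we use the following result.

\begin{theorem}[Tapp {\cite[Theorem 1.1]{Tapp}}]\label{thm:tapp}
Let $\pi:G\to M$ be a Riemannian submersion from a compact Lie group with a bi-invariant metric. Then every horizontal plane of zero curvature in $G$ projects to a plane of zero curvature in $M$.
\end{theorem}

From now on, tangent vectors of $G$ are identified with elements of the Lie algebra $\mathfrak g$ by left translation. Fix $\tilde x\in G$, put $x:=\pi(\tilde x)$, and identify $T_xM$ with the horizontal space at $\tilde x$. For horizontal $p$, the geodesic $\tilde\gamma(\tau)=\tilde x\exp(\tau p)$ is horizontal. A field $X:[0,1]\to\mathfrak g$ along it has covariant derivative $\dot X+\frac12[p,X]$, and $\ip{R(X,p)p}X=\frac14|[p,X]|^2$. Its index is therefore $\int_0^1|\dot X|^2+\ip{\dot X}{[p,X]}\,d\tau$.

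Let $\ell_p:=\ip{p}{\nabla d\pi(\cdot,\cdot)}$, a symmetric bilinear form on $T_{\tilde x}G$. On smooth fields with $X(1)=0$, define the quadratic forms
\begin{align*}
P_p(X,X)&:=\int_0^1\ip{\dot X}{[p,X]}\,d\tau+\ell_p(X(0),X(0)),\\
E_p(X,X)&:=\int_0^1|\dot X|^2\,d\tau+P_p(X,X).
\end{align*}
The point is that $P_p$ is linear in $p$, so that
\begin{equation}\label{affine}
E_{p+r\eta}=E_p+rP_\eta .
\end{equation}
Let $\V_{\tilde x}$ be the space of smooth fields $Z$ with $Z(1)=0$ and $Z(0)$ vertical at $\tilde x$.

The next lemma is a variational form of the submersion inequality of Kim and McCann \cite{KM}.

\begin{lemma}[A lower bound for the MTW tensor]\label{lem:lower}
Let $p\in I(x)$, and let $J$ be the Jacobi field in $M$ with $J(0)=\xi$ and $J(1)=0$. There is a Jacobi field $X$ along $\tilde\gamma$ which projects to $J$ and satisfies $X(1)=0$ and $|\dot X(1)|=|\dot J(1)|$, such that for all $Z\in\V_{\tilde x}$ and $\eta\in T_xM$,
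\[
E_p(X,Z)=0\qquad\text{and}\qquad
\MS_{x,p}(\xi,\eta)\ge-4P_\eta(X,Z)-2E_p(Z,Z).
\]
\end{lemma}
\begin{proof}
Put $\tilde y:=\tilde\gamma(1)$ and $y:=\pi(\tilde y)$. Let $\tilde\gamma_r$ be a variation of $\tilde\gamma$ with fixed endpoint $\tilde y$ and variation field $W$. Since $\pi$ does not increase lengths, the function
\[
r\mapsto\frac12\int_0^1|\dot{\tilde\gamma}_r|^2\,d\tau-\frac12d^2\big(\pi(\tilde\gamma_r(0)),y\big)
\]
is nonnegative, and it vanishes at $r=0$. We compute its second derivative at $0$ with the second variation formula. The terms involving the acceleration of $r\mapsto\tilde\gamma_r(0)$ cancel, leaving $\ell_p(W(0),W(0))$. We obtain
\begin{equation}\label{upper}
E_p(W,W)-\ip{A(x,p)\,d\pi W(0)}{d\pi W(0)}\ge0 .
\end{equation}

Now take the minimizing geodesics from $\exp_x(r\xi)$ to $y$, and lift them horizontally so that they end at $\tilde y$. Let $X$ be the resulting variation field. It is a Jacobi field projecting to $J$, and $\dot X(1)$ is the horizontal lift of $\dot J(1)$. For this variation the function above vanishes identically, so \eqref{upper} is an equality for $X$. Hence $X$ minimizes $E_p$ on $X+\V_{\tilde x}$, and $E_p(X,Z)=0$.

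For small $r$, apply \eqref{upper} at $p+r\eta$ to the field $X+rZ$. By \eqref{affine},
\begin{align*}
\ip{A(x,p+r\eta)\xi}\xi\le{}& E_p(X,X)+rP_\eta(X,X)\\
&+r^2\big(2P_\eta(X,Z)+E_p(Z,Z)\big)+O(r^3),
\end{align*}
with equality at $r=0$. Comparing second derivatives proves the lemma.
\end{proof}

\begin{lemma}[Critical fields]\label{lem:critical}
Let $q$ be any horizontal vector at $\tilde x$. Suppose that $X(1)=0$ and that $E_q(X,Z)=0$ for all $Z\in\V_{\tilde x}$. Then $X$ is a Jacobi field along $\tilde x\exp(\tau q)$, and $\dot X(1)$ is horizontal at $\tilde x\exp q$.
\end{lemma}
\begin{proof}
Integration by parts shows that $X$ is a Jacobi field and that
\begin{equation}\label{bc}
\ip{\nabla_\tau X(0)}{v}=\ell_q(X(0),v)\qquad\text{for all vertical }v .
\end{equation}
Let $f$ be a function on $M$ with $\nabla f(x)=q$. The field $V:=\nabla(f\circ\pi)$ is horizontal and equals $q$ at $\tilde x$. It satisfies $\ip{\nabla_wV}v=\ell_q(w,v)$ for all $w$ and all vertical $v$. So \eqref{bc} says that $\nabla_\tau X(0)-\nabla_{X(0)}V$ is horizontal. This means that $(X(0),\nabla_\tau X(0))$ is tangent at $q$ to the horizontal subbundle $\mathcal H\subseteq TG$. The geodesic flow preserves $\mathcal H$, so $(X(1),\nabla_\tau X(1))=(0,\dot X(1))$ is tangent to $\mathcal H$ as well. Thus $\dot X(1)$ is horizontal.
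\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}, (i)$\Rightarrow$(ii)]
Suppose that $g$ is not uniformly MTW. Then there are $p_j\in I(x_j)$ and $\xi_j,\eta_j\in T_{x_j}M$ with $|\xi_j|^2+|A(x_j,p_j)\xi_j|^2=|\eta_j|=1$ and
\[
\MS_{x_j,p_j}(\xi_j,\eta_j)+j\ip{\xi_j}{\eta_j}^2\le1/j .
\]
Lemma \ref{lem:lower} with $Z=0$ shows that the first term is nonnegative. Hence both $\MS_{x_j,p_j}(\xi_j,\eta_j)$ and $\ip{\xi_j}{\eta_j}$ tend to zero.

Choose $\tilde x_j\in\pi^{-1}(x_j)$, and let $J_j$ and $X_j$ be as in Lemma \ref{lem:lower}. We have $|J_j(0)|^2+|\dot J_j(0)|^2=1$, and $|p_j|$ is bounded. So $|\dot X_j(1)|=|\dot J_j(1)|$ is bounded away from $0$ and $\infty$. Along a subsequence, $\tilde x_j\to\tilde x$, $p_j\to p$, $\eta_j\to\eta$, and $X_j\to X$ smoothly. The limits satisfy
\[
X(1)=0,\qquad u:=\dot X(1)\ne0,\qquad|\eta|=1,\qquad\ip{X(0)}\eta=0 .
\]

Every $Z\in\V_{\tilde x}$ is a smooth limit of fields $Z_j\in\V_{\tilde x_j}$. Apply Lemma \ref{lem:lower} to $\lambda Z_j$, for fixed $\lambda\in\R$, and pass to the limit. This gives $E_p(X,Z)=0$ and $4\lambda P_\eta(X,Z)+2\lambda^2E_p(Z,Z)\ge0$. As $\lambda$ is arbitrary,
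\begin{equation}\label{both}
E_p(X,Z)=P_\eta(X,Z)=0\qquad\text{for all }Z\in\V_{\tilde x}.
\end{equation}
If $Z(0)=0$, then integration by parts and the invariance of the metric give $P_\eta(X,Z)=-\int_0^1\ip{[\eta,\dot X]}Z\,d\tau$. Hence $[\eta,\dot X]\equiv0$, and in particular $[\eta,u]=0$.

By \eqref{affine} and \eqref{both}, Lemma \ref{lem:critical} applies to $q=p+r\eta$ for \emph{every} $r\in\R$. This has two consequences. First, $\ip{X}{p+r\eta}$ is affine in $\tau$ for all $r$, so $\ip X\eta$ is affine. It vanishes at $0$ and $1$, and therefore $u\perp\eta$. Second, both $u$ and $\eta+p/r$ are horizontal at $\tilde x\exp(p+r\eta)$ for all $r>0$. Since $G$ is compact, these points converge along a sequence $r\to\infty$.

At the limit point, $u$ and $\eta$ are nonzero, orthogonal, commuting horizontal vectors. They span a horizontal plane of zero curvature. By Theorem \ref{thm:tapp}, the metric $g$ is not positively curved.
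\end{proof}

\appendix

\section{Radial directions}\label{app:rad}

\begin{lemma}[The MTW tensor with one radial argument]\label{lem:rad}
Suppose that all sectional curvatures are at least $\kappa>0$. Let $q\in I(x)$ and $w\perp q$, and let $J$ be the Jacobi field along $\exp_x(\tau q)$ with $J(0)=w$ and $J(1)=0$. Then
\begin{enumerate}[(i)]
\item $\MS_{x,q}(q,w)\ge\frac23\kappa|q|^2|w|^2$;
\item $\MS_{x,q}(w,q)\ge\frac23\kappa|q|^2|\dot J(1)|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Comparing $J$ with the field $(1-\tau)w$ gives
\begin{equation}\label{comp}
\ip{A(x,q)w}w\le\big(1-\tfrac13\kappa|q|^2\big)|w|^2 .
\end{equation}

(i) Differentiate the identity $A(x,q)q=q$ twice in the direction $w$. This gives $(\partial_wA)q=w-Aw$ and $(\partial_w^2A)q=-2(\partial_wA)w$. Hence $\MS_{x,q}(q,w)=2\ip{w-Aw}w$, and \eqref{comp} applies.

(ii) For $t$ near $1$, let $J_t$ be the Jacobi field with $J_t(0)=w$ and $J_t(t)=0$. Put $v(t):=\dot J_t(t)$ and $\alpha(t):=t^{-1}\ip{A(x,tq)w}w$. The computation leading to \eqref{HJ} gives $\dot\alpha=-|v|^2$.

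Let $N$ be the matrix Jacobi field with $N(0)=0$ and $\dot N(0)=\operatorname{Id}$. Constancy of the Wronskian gives $N^Tv=-w$, so $\dot v=-(\dot NN^{-1})^Tv$. Now $\dot NN^{-1}(1)$ is the Hessian $\bar A$ of $\frac12d^2(x,\cdot)$ at $\exp_xq$. Therefore, with $v=v(1)=\dot J(1)$,
\[
\MS_{x,q}(w,q)=-2\dot\alpha(1)-\ddot\alpha(1)=2\ip{v-\bar Av}{v}.
\]
The vector $v$ is normal to the geodesic, so \eqref{comp} for the reversed geodesic proves the claim.
\end{proof}

\begin{lemma}[Radial derivative of the index form]\label{lem:scale}
Let $(x,p)\in\K$, and let $X=(0,z)$ be $1$-unbroken. Then $\ip{m_1(X,p)}z=-|\dot X(1)|^2$.
\end{lemma}
\begin{proof}
The left-hand side is the derivative of $Q_1(x,\lambda p)(X,X)$ at $\lambda=1$. Replacing $p$ by $\lambda p$ replaces $R(\tau)$ by $\lambda^2R(\lambda\tau)$. Broken Jacobi fields are critical for the index when their values at $0$, $\frac12$ and $1$ are fixed. The derivative is therefore $-\int_0^1\ip{(2R+\tau\dot R)X}X\,d\tau$. The Jacobi equation gives
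\[
\frac d{d\tau}\big(|\dot X|^2+\ip{RX}X\big)=\ip{\dot RX}X,
\qquad
\int_0^1|\dot X|^2\,d\tau=\int_0^1\ip{RX}X\,d\tau .
\]
Integrating by parts, we find $\int_0^1\tau\ip{\dot RX}X\,d\tau=|\dot X(1)|^2-2\int_0^1\ip{RX}X\,d\tau$, and the lemma follows.
\end{proof}

\section{Proof of Lemma \ref{lem:conf}}\label{app:conf}

\begin{proof}
The Christoffel symbols of $\tilde g$ and $g$ differ by terms linear in $d\varphi$. With $H:=\frac12\nabla^2\varphi$, the curvature tensors satisfy (see \cite[Theorem 1.159]{Besse})
\begin{equation}\label{curv}
\begin{split}
\tilde R(w,v)v={}&R(w,v)v-|v|^2Hw-\ip{Hv}vw\\
&+\ip wvHv+\ip{Hw}vv+O(|d\varphi|^2).
\end{split}
\end{equation}

(i) Since $\varphi\ge0$ vanishes on $\gamma$, so does $d\varphi$, and hence $H\dot\gamma=0$. The two connections agree along $\gamma$, and \eqref{curv} gives the formula for $\tilde R(\tau)$. We have $\tilde g\ge g$ with equality on $\gamma$, so $\gamma$ remains minimizing.

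(ii) Consider the geodesics of $g$ and $\tilde g$ with initial velocity $p+r\eta$. They stay within $O(r)$ of $\gamma$, where the Christoffel symbols differ by $O(r^3)$. By Gronwall's inequality, the two geodesics, their velocities and their parallel frames differ by $O(r^3)$. Along them,
\[
H=\tfrac14r^2\,\nabla^4\varphi(Y,Y,\cdot,\cdot)+O(r^3).
\]
On $\gamma$, the tensor $\nabla^4\varphi$ is symmetric, and it vanishes when one argument is $\dot\gamma$. By \eqref{curv}, the Jacobi operators of the two geodesics therefore satisfy
\[
\tilde R_r(\tau)=R_r(\tau)-\tfrac14r^2|p|^2\,\nabla^4\varphi(Y,Y,\cdot,\cdot)+O(r^3).
\]
Broken Jacobi fields are critical for the index, so for every pair $W$,
\begin{align*}
&\big(\tilde Q_1-Q_1\big)(x,p+r\eta)(W,W)\\
&\qquad=\tfrac14r^2|p|^2\int_0^1\nabla^4\varphi(Y,Y,W,W)\,d\tau+O(r^3).
\end{align*}
Thus $Q_1$ and $\partial_\eta Q_1$ are unchanged at $(x,p)$. The only term of $F_1(X,\eta,w)$ that changes is $\partial_\eta^2Q_1(X,X)$, and it increases by the stated amount.
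\end{proof}

\end{document}
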